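\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Bc}{\mathcal B}
\newcommand{\oB}{\overline{\mathcal B}}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Kb}{\mathbf K}
\newcommand{\eb}{\mathbf e}
\newcommand{\og}{\overline\gamma}

\title{Intersection exponents and cut times for random walks\\ on supercritical percolation clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider two independent random walks on the infinite cluster of supercritical bond percolation in $\Zb^2$ or $\Zb^3$. For almost every cluster, we prove that the probability that they reach distance $R$ without intersecting is asymptotic to $VR^{-\xi}$, where $\xi$ is the Brownian intersection exponent. The prefactor $V$ depends on the cluster, has moments of all orders, and vanishes only when the cluster forces an intersection. The same asymptotics hold when intersections are penalized rather than forbidden, however weak the penalty. As applications, we construct the pair of walks conditioned never to intersect, and show that the mean number of cut times of an $n$-step walk, averaged over the cluster, is of order $n^{1-\xi/2}$.
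\end{abstract}

\section{Introduction}
The Brownian intersection exponent $\xi=\xi_d$ describes how rarely two Brownian paths in $\Rb^d$, $d=2,3$, avoid each other. If they start at distance one, the probability that they reach distance $R$ without intersecting is of order $R^{-\xi}$ \cite{Law96a}. In the plane, Lawler, Schramm and Werner \cite{LSW01} proved that $\xi_2=5/4$. In dimension three the value is unknown, but $1/2<\xi_3<1$ \cite{BL90,Law98}.

This exponent is expected to be universal. For simple random walk on $\Zb^d$, the discrete and Brownian exponents were identified in \cite{BL90,CM91,LP00}. Lawler \cite{Law96b} then obtained up-to-constants estimates by means of a separation lemma, and applied them to cut times. Kozma \cite{Koz07} extended the comparison with Brownian motion to a class of isotropic graphs that are roughly isometric to $\Zb^d$. On $\Zb^d$, Shiraishi \cite{Shi12} constructed the pair of walks conditioned never to intersect, and Gao, Li, Panov and Shiraishi \cite{GLPS} proved sharp estimates for cut points.

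The supercritical percolation cluster is the basic test of universality in a disordered medium. It has holes and dead ends of all sizes, so the results above do not cover it. The walk on the cluster does converge to Brownian motion \cite{SS04,BB07,MP07}, but this leaves two difficulties. Non-intersection is a rare event, whose probability is much smaller than the error terms obtained from strong approximation. Moreover, two paths that are close need not meet, particularly in dimension three. To our knowledge, the exponent on the cluster had not been identified, even at the logarithmic level.

We prove that it equals $\xi$ throughout the supercritical phase, and we obtain exact asymptotics. Neither the disorder nor the strength of the repulsion between the walks affects anything at leading order except a multiplicative constant.

\subsection{Non-intersection probabilities on the infinite cluster}
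Fix $d\in\{2,3\}$ and $p\in(p_c(\Zb^d),1]$. Let $\Pb$ be the law of Bernoulli bond percolation $\omega$ with parameter $p$, let $\Cc$ be its infinite cluster, and set $\Pb_0=\Pb(\,\cdot\mid0\in\Cc)$. We write $P_\omega$ and $E_\omega$ for probabilities and expectations concerning independent simple random walks on $\Cc$. Let $\Bc_r(x)$ be the open Euclidean ball of radius $r$ around $x$, let $\Bc_r=\Bc_r(0)$, and let $\tau_r$ be the first time at which a path is outside $\Bc_r$.

An \emph{initial pair} $\og=(\gamma^1,\gamma^2)$ consists of two finite paths in $\Cc$. When both have length zero, we write it as a pair of vertices $(x,y)$. Let $\|\og\|$ be the largest norm of a vertex of $\og$, and set
\[
I(\og)=\#\{(i,j):\gamma^1(i)=\gamma^2(j)\}.
\]
For $R>\|\og\|$, let $\og_R$ be obtained by continuing the two paths with independent random walks $X^1,X^2$, each stopped at $\tau_R$. Fix $u\in[0,1)$ and define, with $0^0=1$,
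\[
w_R=u^{I(\og_R)-I(\og)},\qquad Z_R(\og)=E_\omega[w_R].
\]
For $u=0$ and $x\ne y$, this is the non-intersection probability
\[
Z_R(x,y)=P_\omega\bigl(X^1[0,\tau_R]\cap X^2[0,\tau_R]=\emptyset\bigr).
\]
For $u>0$, it is the partition function of two walks that repel each other through the Domb--Joyce interaction \cite{DJ72}. Our error terms involve the function
\[
\psi(R)=e^{-\sqrt{\log R}}\quad(d=2),\qquad \psi(R)=R^{-1}\quad(d=3).
\]

\begin{theorem}\label{thm:main}
There are constants $c,C>0$, depending only on $d,p,u$, and a random variable $\Rc\ge3$ with $\Pb(\Rc>t)\le Ce^{-t^c}$, such that the following holds almost surely. For every initial pair $\og$ there is a number $V(\og)\ge0$ such that
\begin{equation}\label{eq:main}
\bigl|R^\xi Z_R(\og)-V(\og)\bigr|\le C(\Rc+\|\og\|)^C\,\psi(R)^c
\qquad\text{for all }R>\|\og\|\vee3 .
\end{equation}
Moreover, $V(\og)>0$ if and only if $Z_R(\og)>0$ for every $R$. In particular, $V(\og)>0$ whenever $u>0$. Finally, $V(0,0)$ has finite moments of all orders under $\Pb_0$, and
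\begin{equation}\label{eq:annealed}
\Eb_0[Z_R(0,0)]=R^{-\xi}\bigl(v+O(\psi(R)^c)\bigr),\qquad v=\Eb_0[V(0,0)]\in(0,\infty).
\end{equation}
\end{theorem}

For $u=0$ the exception in the positivity statement does occur: two walks started in the same dead end must both use its exit.

\begin{corollary}\label{cor:measure}
Almost surely, for every $\og$ with $V(\og)>0$, the laws of $(X^1,X^2)$ weighted by $w_R/Z_R(\og)$ converge as $R\to\infty$, in the sense of finite-dimensional distributions. If $\og'$ extends each path of $\og$ by $n$ steps, its limiting probability is
\[
P_\omega(\text{the walks make these steps})\;u^{I(\og')-I(\og)}\,\frac{V(\og')}{V(\og)} .
\]
\end{corollary}

\paragraph{Relation to the lattice case.}
The case $p=1$, $u=0$ is the setting of \cite{Law96b,Shi12,GLPS}, and we claim no novelty there. Two ideas in our proof come from that literature. One is to compare walks with Brownian motions by strong approximation over a range of radii $[r,r^{1+\delta}]$; see also \cite{DGLZ} for a related scheme for percolation arm events. The other is Lawler's observation \cite{Law96b} that, with very high probability, a random path is easy to hit from every nearby point. Here we prove the latter property on the cluster, in a form that produces logarithmically many intersections. We also arrange the comparison as a closed recursion for $R^\xi Z_R$, so that the separation lemma is needed only for Brownian motion. This matters because dead ends rule out a separation lemma on the cluster that is uniform over initial pairs.

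\subsection{Walks of fixed length and cut times}
Define $\widetilde Z_n(\og)$ in the same way as $Z_R(\og)$, but with each walk run for $n$ steps. For a single walk $X$ started at $0$, let
\[
L_n=\#\{0\le k<n:X[0,k]\cap X[k+1,n]=\emptyset\}
\]
be the number of cut times of $X[0,n]$.

\begin{theorem}\label{thm:time}
There are constants $c_1,c_2>0$, depending only on $d,p,u$, such that almost surely, for every initial pair $\og$,
\begin{equation}\label{eq:time}
c_1V(\og)\le\liminf_{n\to\infty}n^{\xi/2}\widetilde Z_n(\og)
\le\limsup_{n\to\infty}n^{\xi/2}\widetilde Z_n(\og)\le c_2V(\og).
\end{equation}
Furthermore, for all $n\ge1$,
\[
c_1n^{1-\xi/2}\le\Eb_0E_\omega[L_n]\le c_2n^{1-\xi/2}.
\]
\end{theorem}

Thus, on the planar cluster, two $n$-step walks avoid each other with probability of order $n^{-5/8}$ unless an intersection is forced, and the mean number of cut times is of order $n^{3/8}$. We do not prove that the limit in \eqref{eq:time} exists.

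The paper is arranged as follows.
\begin{itemize}
\item \textbf{Section 2:} We state the results on percolation and Brownian motion that we use, and extend the Brownian estimates to arbitrary compact obstacles.
\item \textbf{Section 3:} We show that walks on the cluster that come close are very likely to intersect many times. This allows us to replace them by Brownian motions between radii $r$ and $r^{1+\delta}$.
\item \textbf{Section 4:} We iterate this comparison and prove Theorem~\ref{thm:main}. For positivity, we first treat well-separated pairs, and then use Menger's theorem to reduce to that case.
\item \textbf{Section 5:} We pass from radii to times and prove Theorem~\ref{thm:time}.
\end{itemize}

\section{Preliminaries}
\subsection{Notation}
The letters $c,C$ denote positive constants that may change from line to line. Unless stated otherwise, they depend only on $d,p,u$. We often use the same symbol for a path and its range. Let $\eb$ be the first coordinate vector, and let
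\[
A_t=\{x\in\Rb^d:x\cdot\eb\ge t|x|\}.
\]
The only numerical information we need about $\xi$ is that $0<\xi<2$. The function $\psi$ is decreasing and, for $R\ge3$ and $0<\theta\le1$,
\begin{equation}\label{eq:psi}
R^{-1}\le\psi(R),\qquad\psi(R^\theta)\le\psi(R)^\theta,\qquad
\sum_{k\ge0}\psi(2^kR)^\theta\le C_\theta\,\psi(R)^{\theta/2}.
\end{equation}

\subsection{The infinite cluster}
We use two continuous-time versions of the walk. The constant-speed walk $Y$ jumps at rate one, and the variable-speed walk jumps from $x$ at rate $\deg(x)\in[1,2d]$. Both have the simple random walk as their jump chain. Let
\[
\mathsf p_t(x,y)=P^x_\omega(Y_t=y)/\deg(y),
\]
which is symmetric and at most $1$. We rely on the following three results.

\begin{enumerate}[(P1)]
\item \emph{Heat kernel bounds} \cite[Theorem 1]{Bar04}. There are random variables $S_x$ with $\Pb(x\in\Cc,\,S_x\ge t)\le Ce^{-t^c}$ such that, for $x,y\in\Cc$ and $t\ge S_x\vee|x-y|_1$,
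\[
ct^{-d/2}e^{-C|x-y|^2/t}\le\mathsf p_t(x,y)\le Ct^{-d/2}e^{-c|x-y|^2/t}.
\]
\item \emph{Strong approximation} \cite[Theorem 1.1, with $\delta=1/60$]{GSX}. There are random variables $T_x$ with $\Pb(x\in\Cc,\,T_x\ge t)\le Ce^{-t^c}$ with the following property. The variable-speed walk $X$ from $x\in\Cc$ can be coupled with a Brownian motion $W$ from $x$, whose covariance is a fixed positive multiple of the identity, so that
\[
E_\omega\Bigl[\sup_{t\le T}|X_t-W_t|\Bigr]\le CT^{0.35}\qquad\text{for }T>T_x .
\]
\item \emph{Local uniqueness} \cite{PP96}; see also \cite{AP96}. With probability at least $1-Ce^{-cn}$, a given lattice cube of side $n$ contains an open path joining two opposite faces, and the restriction of $\omega$ to the cube has only one component of diameter at least $n/10$.
\end{enumerate}

Call $r$ \emph{good} if $S_x\vee T_x\le r^{1/10}$ for all $x\in\Cc\cap\Bc_{r^2}$. Let $\Rc$ be the smallest integer, at least $3$, such that every real $r\ge\Rc$ is good. A union bound gives $\Pb(\Rc>t)\le Ce^{-t^c}$. This is the random variable of Theorem~\ref{thm:main}.

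\begin{lemma}\label{lem:exit}
Let $r\ge\Rc\vee C$ and $x\in\Cc\cap\Bc_{r^2}$. For $t\ge r$ and $\lambda>0$, both the discrete-time walk and the constant-speed walk satisfy
\begin{equation}\label{eq:fast}
P^x_\omega\Bigl(\sup_{s\le t}|X_s-x|\ge\lambda\sqrt t\Bigr)\le C/\lambda .
\end{equation}
The discrete-time walk also satisfies, for all $m\ge0$,
\begin{equation}\label{eq:slow}
P^x_\omega(\tau_{2r}>m)\le Ce^{-cm/r^2}.
\end{equation}
\end{lemma}
\begin{proof}
For the variable-speed walk, \eqref{eq:fast} follows from (P2) and Markov's inequality. The constant-speed walk is obtained by slowing it down. Given the jump chain, the variable-speed walk makes at least $t$ jumps by time $2t$ with probability at least $1/2$. This gives \eqref{eq:fast} in discrete time.

By (P2), if $M$ is a large constant, the variable-speed walk stays in $\Bc_{2r}$ until time $Mr^2$ with probability at most $1/4$. Given the jump chain, it makes at most $4dMr^2$ jumps by that time with probability at least $1/2$. Hence $P^x_\omega(\tau_{2r}>4dMr^2)\le1/2$ in discrete time, and \eqref{eq:slow} follows by iteration.
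\end{proof}

The next lemma builds open connections along a prescribed route, even after one vertex has been deleted.

\begin{lemma}\label{lem:tube}
Almost surely, the following holds for all large integers $\rho$. For every $v\in\Zb^d$ and every connected set $\mathcal S\subseteq\Bc_{2\rho}$, there is a connected subgraph $U$ of open edges, not containing $v$, such that
\begin{enumerate}[(i)]
\item the Hausdorff distance between $U$ and $\mathcal S$ is at most $\rho^{2/3}$;
\item $U$ meets every open path that avoids $v$, has a vertex in $\mathcal S$, and has diameter at least $\rho^{2/3}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\omega^v$ be $\omega$ with the edges at $v$ closed. If $p<1$, its law is $\Pb$ conditioned on an event of probability $(1-p)^{2d}$, so (P3) holds for $\omega^v$. If $p=1$, this is obvious. Set $n=10\lfloor\sqrt\rho\rfloor$. By the Borel--Cantelli lemma, for all large $\rho$, the event in (P3) holds in every $\omega^v$ for every cube of side $n$ or $n/5$ in $\Bc_{3\rho}$.

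For $y\in\Zb^d$ within distance $2$ of $\mathcal S$, let $U_y$ be the large component of $\omega^v$ in the cube of side $n$ centered at $y$. If $|y-y'|\le5$, then $U_y$ and $U_{y'}$ both contain a given crossing of the cube of side $n/5$ centered at $y$. Since $\mathcal S$ is connected, so is $U=\bigcup_yU_y$. Property (i) is clear. A path as in (ii) through $y\in\mathcal S$ has a subpath of diameter at least $n/10$ in the cube of side $n$ centered at $y$, and this subpath lies in $U_y$.
\end{proof}

\subsection{Non-intersecting Brownian motions}
A \emph{configuration of radius $s$} is a quadruple $\Kb=(K_1,K_2,z_1,z_2)$ of two compact subsets and two points of $\oB_s$. The sets may be empty and may overlap. Let $W^1,W^2$ be independent Brownian motions from $z_1,z_2$. For $R\ge s$, define
\[
\Nc_R(\Kb)=\bigl\{W^i[0,\tau_R]\cap(K_{3-i}\cup W^{3-i}[0,\tau_R])=\emptyset\ \text{ for }i=1,2\bigr\},
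\qquad q_R(\Kb)=P(\Nc_R(\Kb)).
\]
We call $\Kb$ \emph{standard} if $|z_1|=|z_2|=s$, $K_1\cap K_2=\{0\}$, and each $K_i$ is the range of a continuous path from $0$ to $z_i$ that lies in $\Bc_s\setminus\{0\}$ at all intermediate times.

We use the following consequences of Lawler's separation lemma. For $d=3$, see \cite[Proposition 2.8, Theorem 2.9 and Corollary 3.5]{LV12}. For $d=2$, see \cite{Law95,Law96a}. The convergence statement is recalled for both dimensions in \cite[Proposition 2.4.1]{Shi12}. Every configuration of radius $1$ satisfies
\begin{equation}\label{eq:Bup}
q_L(\Kb)\le CL^{-\xi},\qquad L\ge1.
\end{equation}
There is a function $Q$ on standard configurations of radius $1$ such that, for these configurations and $L\ge e$,
\begin{equation}\label{eq:Bsharp}
|L^\xi q_L(\Kb)-Q(\Kb)|\le C\psi(L)^c,\qquad q_L(\Kb)\ge c\,q_e(\Kb)L^{-\xi}.
\end{equation}
Other radii are handled by scaling. Our obstacles will be neighborhoods of lattice paths, which are not standard. To treat them, we first check that the part of an obstacle near the origin has little effect.

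\begin{lemma}\label{lem:return}
Let $0<\epsilon\le1/2$, and let $\Kb$ have radius $1$, with $|z_1|=|z_2|=1$. Suppose that each $K_i$ contains a curve from $\oB_\epsilon$ to $z_i$. Then, for $L\ge1$,
\[
P\bigl(\Nc_L(\Kb),\ (W^1[0,\tau_L]\cup W^2[0,\tau_L])\cap\oB_\epsilon\ne\emptyset\bigr)\le C\epsilon^{1/2}L^{-\xi}.
\]
\end{lemma}
\begin{proof}
By symmetry, consider a visit of $W^1$ to $\oB_\epsilon$ between $\tau_{2^k}$ and $\tau_{2^{k+1}\wedge L}$, where $1\le2^k<L$. The event $\Nc_{2^k}(\Kb)$ has probability at most $C2^{-k\xi}$. Given both paths up to radius $2^k$, the probability that $W^1$ goes on to $\oB_\epsilon$ without meeting $K_2\cup W^2[0,\tau_{2^k}]$ is at most $C(\epsilon2^{-k})^{1/2}$. For $d=2$ this is the Beurling estimate, and for $d=3$ the probability of reaching $\oB_\epsilon$ at all is $\epsilon2^{-k}$. Finally, non-intersection from radius $2^{k+1}\wedge L$ to radius $L$ has conditional probability at most $C(2^k/L)^\xi$. Multiply the three bounds and sum over $k$.
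\end{proof}

\begin{lemma}\label{lem:Cauchy}
For every configuration $\Kb$ of radius $1$ and all $L'\ge L\ge1$,
\[
|(L')^\xi q_{L'}(\Kb)-L^\xi q_L(\Kb)|\le C\psi(L)^c .
\]
\end{lemma}
\begin{proof}
By \eqref{eq:Bup}, we may assume that $L$ is large. Set $t=\sqrt L$. On $\Nc_t=\Nc_t(\Kb)$, we define two configurations of radius $t$ with endpoints $W^i(\tau_t)$. The first, $\Kb_t$, has sets $K_i\cup W^i[0,\tau_t]$. In the second, $\widehat\Kb_t$, the $i$-th set is the part of $W^i[0,\tau_t]$ after its last visit to $\oB_2$, joined to the origin by a radial segment. This configuration is standard.

Let $G$ be the event that neither Brownian motion visits $\oB_2$ between $\tau_{\sqrt t}$ and $\tau_t$. By \eqref{eq:Bup} up to radius $\sqrt t$ and Lemma~\ref{lem:return} afterwards,
\[
P(\Nc_t\setminus G)\le Ct^{-\xi-1/4}.
\]
On $\Nc_t\cap G$, the two configurations agree outside $\oB_{\sqrt t}$. Applying Lemma~\ref{lem:return} to both gives
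\[
|q_{L'}(\Kb_t)-q_{L'}(\widehat\Kb_t)|\le Ct^{-1/4}(t/L')^\xi .
\]
Since $q_{L'}(\Kb)=E[q_{L'}(\Kb_t);\Nc_t]$, these estimates, \eqref{eq:Bup} and \eqref{eq:Bsharp} yield
\[
(L')^\xi q_{L'}(\Kb)=t^\xi E\bigl[Q(t^{-1}\widehat\Kb_t);\Nc_t\bigr]+O\bigl(t^{-1/4}+\psi(t)^c\bigr).
\]
The main term does not depend on $L'\ge L$, so the lemma follows from \eqref{eq:psi}.
\end{proof}

\begin{lemma}\label{lem:cones}
There is $\epsilon_0\in(0,1/8)$ with the following property. Suppose that $\Kb$ has radius $1$, that $K_1$ and $-K_2$ lie in $\oB_{\epsilon_0}\cup A_{1/2}$, and that $z_1$ and $-z_2$ lie in $A_{3/4}\setminus\Bc_{1/4}$. Then $q_L(\Kb)\ge cL^{-\xi}$ for all $L\ge1$.
\end{lemma}
\begin{proof}
By monotonicity we may take $L\ge2e$. With probability at least $c$, both $W^1$ and $-W^2$ stay in $A_{1/2}\setminus\oB_{1/8}$ until $\tau_2$, and are in $A_{3/4}$ at that time. Condition on two such paths.

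Take a path that leaves the origin along $\eb$, fills $A_{1/2}\cap(\oB_1\setminus\Bc_{\epsilon_0})$ as a Peano curve ending at $z_1$, and then follows $W^1[0,\tau_2]$. Do the same in the opposite cone with $W^2$. This gives a standard configuration $\Kb'$ of radius $2$. Keeping the two Brownian motions in their cones shows that $q_{2e}(\Kb')\ge c$. By \eqref{eq:Bsharp}, $q_L(\Kb')\ge c'L^{-\xi}$, with $c'$ independent of $\epsilon_0$. If $\epsilon_0$ is small, Lemma~\ref{lem:return} shows that, with probability at least $c'L^{-\xi}/2$, the event $\Nc_L(\Kb')$ occurs and both continuations avoid $\oB_{\epsilon_0}$. In that case $\Nc_L(\Kb)$ occurs.
\end{proof}

\section{Comparison with Brownian motion}
Throughout this section we fix $\eta\in(0,1/10]$ and use the three lengths
\[
\Delta=r^{1-\eta},\qquad\Lambda=r^{1-\eta/2},\qquad\Lambda'=r^{1-\eta/4}.
\]
We always assume that $r\ge\Rc\vee r_\eta$, where $r_\eta$ is a sufficiently large deterministic constant. For an initial pair with $\|\og\|\le r+1$, let $\og^+$ be the configuration of radius $2r$ formed by the closed $\Delta$-neighborhoods of the two paths and by their endpoints. The thickening is needed because a lattice path is polar for three-dimensional Brownian motion.

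\begin{proposition}\label{prop:compare}
There is $b=b(\eta,d,p,u)>0$ such that the following holds for $4r\le R\le r^{1.01}$.
\begin{enumerate}[(i)]
\item If $\|\og\|\le r+1$, then
\[
q_R(\og^+)-r^{-b}\le Z_R(\og)\le C(r/R)^\xi+r^{-b}.
\]
\item If $\|\og\|\le r^{1-\eta}$, then
\[
\bigl|Z_R(\og)-E_\omega[w_r\,q_R(\og_r^+)]\bigr|\le r^{-b}Z_r(\og)+2r^{-10}.
\]
\end{enumerate}
\end{proposition}

The main error in (ii) is proportional to $Z_r(\og)$, which is what will permit iteration. We prove the proposition at the end of the section, after showing that paths that come within distance $O(\Delta)$ of each other are very likely to intersect many times.

\subsection{Hitting a random path}
We begin with an estimate at a single scale.

\begin{lemma}\label{lem:onescale}
For every $\epsilon\in(0,1)$ there are $\theta>0$ and $M\ge2$ such that the following holds once $r$ is large in terms of $\epsilon$. Let $r^{0.9}\le\ell\le r$ and $|z|\le2r^{1.01}$, and let $y\in\Cc$ satisfy $\bigl||y-z|-\ell\bigr|\le1$. Let $\Gamma$ be the range of a walk from $y$ stopped on leaving $\Bc_{\ell/8}(y)$. Then, with probability at least $1-\epsilon$,
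\begin{equation}\label{eq:visible}
P^x_\omega\bigl(\text{an independent walk hits $\Gamma$ before leaving }\Bc_{M\ell}(z)\mid\Gamma\bigr)\ge\theta
\quad\text{for all }x\in\Cc\cap\Bc_{\ell/2}(z).
\end{equation}
The same holds for Brownian motions, with $\Rb^d$ in place of $\Cc$ and $|y-z|=\ell$.
\end{lemma}
\begin{proof}
Run the constant-speed walk $Y$ from $y$ until time $t=\kappa\ell^2$. By \eqref{eq:fast}, we can choose $\kappa=\kappa(\epsilon)\le1$ so that the event $G$ that it stays in $\Bc_{\ell/8}(y)$ has probability at least $1-\epsilon/2$. Let $\nu(w)$ be the time it spends at $w$, and set
\[
g(w,w')=\int_0^{\ell^2}\mathsf p_s(w,w')\,ds,\qquad
\mathcal E=\sum_{w,w'}\nu(w)g(w,w')\nu(w').
\]
The Markov property and the semigroup identity give
\[
E_\omega[\mathcal E;G]\le2t\max_{w\in\Cc\cap\Bc_{\ell/8}(y)}\int_0^{2\ell^2}s\,\mathsf p_s(w,w)\,ds
\le2t\bigl(r^{1/5}+C\ell^{4-d}\bigr)\le C\ell^{6-d}.
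\]
Here we used $\mathsf p_s\le1$ for $s\le r^{1/10}$ and (P1) for larger $s$. Thus, with probability at least $1-\epsilon$, the event $G$ occurs and $\mathcal E\le C\epsilon^{-1}\ell^{6-d}$. Fix such a path, and note that $\nu$ is supported on $\Gamma$.

Let $Y'$ be an independent constant-speed walk from $x$, and put $J=\int_{\ell^2}^{2\ell^2}\nu(Y'_s)\,ds$. By (P1), $\mathsf p_s(x,w)$ is comparable to $\ell^{-d}$ for $s\in[\ell^2,2\ell^2]$ and $w\in\Gamma$. Hence
\[
E^x_\omega[J]\ge c\kappa\ell^{4-d},\qquad
E^x_\omega[J^2]\le C\ell^{2-d}\mathcal E\le C\epsilon^{-1}\ell^{8-2d}.
\]
By the Cauchy--Schwarz inequality, $P^x_\omega(J>0)\ge c\kappa^2\epsilon=:2\theta$. By \eqref{eq:fast}, for $M$ large, $Y'$ leaves $\Bc_{M\ell}(z)$ by time $2\ell^2$ with probability at most $\theta$. This proves \eqref{eq:visible}.

For Brownian motion take $M=2$. Since $d\le3$, the set $\Gamma$ is almost surely non-polar, so the hitting probability is a positive harmonic function on $\Bc_{3\ell/4}(z)$. Its infimum over $\Bc_{\ell/2}(z)$ is a positive random variable whose law does not depend on $\ell,y,z$. It suffices to choose $\theta$ small.
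\end{proof}

Given $a>0$, we say that $K\subseteq\Cc$ is \emph{hittable from} $z\in\Cc$ if, with probability at least $1-r^{-a}$, a walk from $z$ visits at least $a\log r$ different vertices of $K\setminus\{z\}$ before leaving $\Bc_\Lambda(z)$. For Brownian motion and $K\subseteq\Rb^d$ we use the same term, but require only that $K$ be hit.

\begin{lemma}\label{lem:hittable}
There is $a=a(\eta,d,p)>0$ such that the following holds. Let $y\in\Cc$ and $|y|+r/2\le\rho\le r^{1.01}$, and let $X$ be a walk from $y$. With probability at least $1-r^{-10}$, the set $X[0,\tau_\rho]$ is hittable from every $z\in\Cc$ within distance $4\Delta$ of it. The same holds for Brownian motion, with $\Rb^d$ in place of $\Cc$.
\end{lemma}
\begin{proof}
The argument is the same in both cases. Fix $z_0\in\Zb^d$ with $|z_0|\le2r^{1.01}$, and set $m=r^{1-3\eta/4}$. We select radii $\ell$ and stopping times $\sigma_\ell$ as follows.
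\begin{itemize}
\item If $|y-z_0|\ge m$, take the powers of $4$ in $[20\Delta,m/4]$, and let $\sigma_\ell$ be the hitting time of $\oB_\ell(z_0)$.
\item If $|y-z_0|<m$, take the powers of $4$ in $[4m,r^{1-5\eta/8}]$, and let $\sigma_\ell$ be the exit time of $\Bc_\ell(z_0)$.
\end{itemize}
In either case there are $n\ge c\eta\log r$ radii. If $\sigma_\ell<\infty$, let $\Gamma_\ell$ be the piece of the path from $\sigma_\ell$ until it has moved by distance $\ell/8$. It lies in the annulus $\{3\ell/4\le|x-z_0|\le5\ell/4\}$, so the pieces are disjoint in space and in time.

If $X[0,\tau_\rho]$ comes within distance $5\Delta$ of $z_0$, then it contains all $n$ pieces. Indeed, in the first case they are completed before that approach. In the second case they are completed before the path leaves $\Bc_\Lambda(z_0)\subseteq\Bc_\rho$.

Call $\ell$ \emph{bad} if $\sigma_\ell<\infty$ and $\Gamma_\ell$ fails \eqref{eq:visible} with center $z_0$. By Lemma~\ref{lem:onescale} and the strong Markov property, the probability that at least half of the radii are bad is at most $2^n\epsilon^{n/2}$. Choose $\epsilon=\epsilon(\eta)$ so that this is at most $r^{-14}$. There are at most $r^4$ choices of $z_0$. So, with probability at least $1-r^{-10}$, fewer than half of the radii are bad for each of them.

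Fix such a path, a point $z$ within distance $4\Delta$ of it, and $z_0\in\Zb^d$ with $|z-z_0|\le1$. Among the radii that are not bad, we can choose $\ell_1<\dots<\ell_k$ with $\ell_{j+1}\ge4M\ell_j$ and $k\ge c_\eta\log r$. Now run an independent walk from $z$. It starts in $\Bc_{\ell_1/2}(z_0)$, and it is in $\Bc_{\ell_{j}/2}(z_0)$ when it first leaves $\Bc_{M\ell_{j-1}}(z_0)$. By \eqref{eq:visible}, the number of pieces $\Gamma_{\ell_j}$ that it hits before leaving $\Bc_{M\ell_k}(z_0)\subseteq\Bc_\Lambda(z)$ dominates a binomial variable with parameters $k$ and $\theta$. This number is at least $\theta k/2$ with probability at least $1-e^{-\theta k/8}$. The pieces are disjoint and do not contain $z$, so the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:compare}}
Let $K_1,K_2$ be subsets, possibly empty, and $z_1,z_2$ be points of $\Cc\cap\oB_{r+1}$. Let $K_i^+$ be the closed $\Delta$-neighborhood of $K_i$, and set $\Kb^+=(K_1^+,K_2^+,z_1,z_2)$. For independent walks $X^i$ from $z_i$, define the set of contacts
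\[
D=\bigcup_{i=1,2}X^i[1,\tau_R]\cap\bigl(K_{3-i}\cup X^{3-i}[0,\tau_R]\bigr).
\]

\begin{lemma}\label{lem:contacts}
There is $b'=b'(\eta,d,p)>0$ such that, for $4r\le R\le r^{1.01}$,
\begin{equation}\label{eq:nocontact}
P_\omega(D=\emptyset)\ge q_R(\Kb^+)-r^{-b'}.
\end{equation}
If each $K_i$ is hittable from every vertex of $\Cc$ within distance $2\Delta$ of it, then also
\begin{equation}\label{eq:fewcontacts}
P_\omega(|D|<a\log r)\le q_R(\Kb^+)+r^{-b'}.
\end{equation}
\end{lemma}
\begin{proof}
The set $D$ depends only on the jump chains, so we may run $X^1,X^2$ at variable speed. Couple them with Brownian motions $W^1,W^2$ by (P2), using independent couplings. We first exclude contacts near the outer sphere. Let $\sigma_i$ and $\sigma_i'$ be the times at which $W^i$ reaches radii $R-3\Lambda$ and $R+\Lambda$, and let $y_i=W^i(\sigma_i)$. Put $T=r^{2.1}$, and let $G$ be the event that, for $i=1,2$,
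\begin{enumerate}[(a)]
\item $\sigma_i'\le T$ and $|X^i_t-W^i_t|\le\Delta$ for all $t\le T$;
\item $W^i[\sigma_i,\sigma_i']\subseteq\Bc_{\Lambda'}(y_i)$;
\item $W^{3-i}[0,\sigma'_{3-i}]\cap\Bc_{3\Lambda'}(y_i)=\emptyset$.
\end{enumerate}
By Markov's inequality, (a) fails with probability at most $CR^2/T+CT^{0.35}/\Delta\le Cr^{-0.08}$. By the gambler's ruin estimate in a half-space, (b) fails with probability at most $C\Lambda/\Lambda'$. If $W^{3-i}$ enters $\Bc_{3\Lambda'}(y_i)$ before $\sigma'_{3-i}$, it has conditional probability at least $c$ of leaving $\Bc_{R+\Lambda}$ within distance $C\Lambda'$ of $y_i$. Since it starts in $\Bc_{R/2}$ and is independent of $y_i$, the Poisson kernel shows that (c) fails with probability at most $C\Lambda'/R$. Altogether,
\[
P_\omega(G^c)\le Cr^{-\eta/4}.
\]

Consider the events
\[
H_0=\{\operatorname{dist}(W^1[0,\sigma_1],W^2[0,\sigma_2])\le2\Delta\},\qquad
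H_i=\{W^i[0,\sigma_i]\cap K^+_{3-i}\ne\emptyset\},\quad i=1,2,
\]
and write $\Nc=\Nc_R(\Kb^+)$. On $G$, both $X^i$ and $W^i$ first leave $\Bc_R$ during $[\sigma_i,\sigma_i']$. By (b) and (c), the piece $W^i[\sigma_i,\sigma_i']$ is at distance more than $2\Delta$ from $\oB_{2r}$ and from $W^{3-i}[0,\sigma'_{3-i}]$. Together with (a), this gives
\begin{equation}\label{eq:inclusion}
G\cap\bigl(\{D\ne\emptyset\}\cup\Nc^c\bigr)\subseteq H_0\cup H_1\cup H_2 .
\end{equation}
In what follows, the Markov property is applied either to the Brownian motions alone or to the walks alone. No Markov property of the coupling is needed.

The events $H_1$ and $H_2$ are disjoint from $\Nc$. On $H_0$, the first point $z$ at which $W^1$ is within distance $2\Delta$ of $W^2[0,\tau_R]$ is reached by time $\sigma_1$, so $\Bc_\Lambda(z)\subseteq\Bc_R$. Conditioning on $W^2$ and using the Brownian case of Lemma~\ref{lem:hittable}, we obtain $P(H_0\cap\Nc)\le r^{-10}+r^{-a}$. By \eqref{eq:inclusion},
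\[
P_\omega(\Nc,\ D\ne\emptyset)\le Cr^{-\eta/4}+r^{-10}+r^{-a},
\]
which proves \eqref{eq:nocontact}.

On $G\cap H_0$, the walk $X^1$ comes within distance $4\Delta$ of $X^2[0,\tau_R]$ before leaving $\Bc_{R-2\Lambda}$. On $G\cap H_i$, $i=1,2$, the walk $X^i$ comes within distance $2\Delta$ of $K_{3-i}$ before leaving $\Bc_{R-2\Lambda}$. Apply the strong Markov property at the first such approach, using Lemma~\ref{lem:hittable} in the former case and the hypothesis in the latter. With \eqref{eq:inclusion}, we get
\[
P_\omega(\Nc^c,\ |D|<a\log r)\le Cr^{-\eta/4}+r^{-10}+3r^{-a}.
\]
This proves \eqref{eq:fewcontacts}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compare}]
Let $\|\og\|\le r+1$, and take $K_i$ and $z_i$ to be the range and the endpoint of $\gamma^i$. The number of new intersections $I(\og_R)-I(\og)$ is at least $|D|$, and it is zero if $D=\emptyset$. Therefore
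\begin{equation}\label{eq:sandwich}
P_\omega(D=\emptyset)\le Z_R(\og)\le P_\omega(|D|<a\log r)+u^{a\log r}.
\end{equation}
Since $u<1$, we can choose $b>0$ so that $r^{-b'}+u^{a\log r}\le r^{-b}$. The lower bound in (i) now follows from \eqref{eq:nocontact}. For the upper bound, replace both $K_i$ by the empty set. This can only decrease $D$, and it makes the hypothesis of \eqref{eq:fewcontacts} vacuous. Then use \eqref{eq:Bup}.

Now let $\|\og\|\le\Delta$. By the strong Markov property, $Z_R(\og)=E_\omega[w_rZ_R(\og_r)]$. Any point within distance $2\Delta$ of the $i$-th path of $\og_r$ is within distance $4\Delta$ of its random part $X^i[0,\tau_r]$. By Lemma~\ref{lem:hittable}, the two paths of $\og_r$ thus satisfy the hypothesis of \eqref{eq:fewcontacts}, outside an event of probability at most $2r^{-10}$. When they do, \eqref{eq:sandwich} and Lemma~\ref{lem:contacts} give $|Z_R(\og_r)-q_R(\og_r^+)|\le r^{-b}$. Multiplying by $w_r\le1$ and taking expectations proves (ii).
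\end{proof}

\section{Sharp asymptotics}
In this section we prove Theorem~\ref{thm:main}. Given an initial pair $\og$, write $f(R)=R^\xi Z_R(\og)$.

\subsection{Existence of the limit}
\begin{proposition}\label{prop:limit}
For every $\eta\in(0,1/10]$ there are $\delta\in(0,\eta/20]$ and $c_\eta,C_\eta>0$ with the following property. Suppose that $r_0\ge\Rc\vee C_\eta$ and $\|\og\|\le r_0^{1-\eta}$, and set $R_0=r_0^{1+\delta}$. Then $V(\og)=\lim_{R\to\infty}f(R)$ exists, and
\[
|f(R)-V(\og)|\le C_\eta\,\psi(R)^{c_\eta}\Bigl(1+\sup_{r_0\le s\le R_0}f(s)\Bigr),\qquad R\ge R_0 .
\]
\end{proposition}
\begin{proof}
Constants in this proof may depend on $\eta$. Let $\delta=\min\{b/4,\eta/20\}$, with $b$ from Proposition~\ref{prop:compare}. Take $R\ge R_0$ and $R'\in[R,2R]$, and set $r=R^{1/(1+\delta)}\ge r_0$. Both $R$ and $R'$ lie in $[4r,r^{1.01}]$. The configuration $\og_r^+$ has radius $2r$, so Lemma~\ref{lem:Cauchy} gives
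\[
|(R')^\xi q_{R'}(\og_r^+)-R^\xi q_R(\og_r^+)|\le Cr^\xi\psi(r^\delta/2)^c .
\]
Multiply by $w_r$, take expectations, and apply Proposition~\ref{prop:compare}(ii) at $R$ and at $R'$. As $\xi<2$, we obtain
\begin{equation}\label{eq:recursion}
|f(R')-f(R)|\le C\bigl(\psi(r^\delta/2)^c+r^{2\delta-b}\bigr)f(r)+Cr^{-7}
\le C\psi(R)^{c'}\bigl(1+f(r)\bigr).
\end{equation}
Let $M_k=1+\sup\{f(s):r_0\le s\le2^kR_0\}$. By \eqref{eq:recursion},
\[
M_{k+1}\le\bigl(1+C\psi(2^kR_0)^{c'}\bigr)M_k .
\]
By \eqref{eq:psi}, it follows that $\sup_kM_k\le CM_0$. Insert this bound in \eqref{eq:recursion} and sum over the radii $R,2R,4R,\dots$ to get
\[
\sup_{R'\ge R}|f(R')-f(R)|\le CM_0\psi(R)^{c'/2}.
\]
This proves the proposition.
\end{proof}

\subsection{Positivity of the limit}
Recall $\epsilon_0$ from Lemma~\ref{lem:cones}. We call an initial pair \emph{$\rho$-separated} if each path ends at its first exit from $\Bc_\rho$, one path lies in $\Bc_{\epsilon_0\rho}\cup A_{3/4}$, and the other lies in $\Bc_{\epsilon_0\rho}\cup(-A_{3/4})$. Positivity rests on the following two lemmas.

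\begin{lemma}\label{lem:separated}
If $\rho\ge\Rc\vee C$, then $V(\og)>0$ for every $\rho$-separated pair $\og$.
\end{lemma}

\begin{lemma}\label{lem:extend}
Almost surely, for every initial pair $\og$ with $Z_R(\og)>0$ for all $R$, and for every sufficiently large integer $\rho$, there is a $\rho$-separated extension $\og'$ of $\og$ with $u^{I(\og')-I(\og)}>0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:separated}]
Apply Proposition~\ref{prop:compare}(i) with $\eta=1/10$ and $r=\rho$. Let $b$ be the corresponding exponent, and set $\lambda=\min\{b/4,1/100\}$. After scaling by $1/(2\rho)$, the configuration $\og^+$ satisfies the hypothesis of Lemma~\ref{lem:cones}. For $R\le\rho^{1+\lambda}$ we have $(\rho/R)^\xi\ge\rho^{-b/2}$, so the error $\rho^{-b}$ is negligible. Hence
\begin{equation}\label{eq:window}
c\rho^\xi\le f(R)\le C\rho^\xi,\qquad4\rho\le R\le\rho^{1+\lambda}.
\end{equation}
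Next apply Proposition~\ref{prop:limit} with $\eta=\lambda/4$ and $r_0=\rho^{1+\lambda/2}$. For large $\rho$ we have $r_0^{1-\eta}\ge\rho+1$, and $[r_0,R_0]$ lies in the range of \eqref{eq:window}. Therefore
\[
V(\og)\ge f(R_0)-C\rho^\xi\psi(R_0)^{c'}\ge\rho^\xi\bigl(c-C\psi(\rho)^{c'}\bigr),
\]
which is positive for large $\rho$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:extend}]
We first choose the outer parts of the two paths. Apply Lemma~\ref{lem:tube} to the segments $\{\pm t\eb:\epsilon_0\rho/2\le t\le3\rho/2\}$. This gives self-avoiding open paths
\[
\pi^\pm\subseteq(\pm A_{3/4})\setminus\Bc_{\epsilon_0\rho/3}
\]
that start within distance $\rho^{2/3}$ of $\pm\epsilon_0\rho\,\eb/2$ and end at their first exit from $\Bc_\rho$.

Given a finite set $F$ and a vertex $x$, the following holds for all large $\rho$.
\begin{quote}
$(*)$ Let $v\notin\pi^+\cup\pi^-$, and suppose that an infinite self-avoiding open path from $x$ avoids $F\cup\{v\}$. Then, for either sign, $x$ is joined to $\pi^\pm$ by an open path in $\Bc_{\epsilon_0\rho}$ that avoids $F\cup\{v\}\cup\pi^\mp$.
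\end{quote}
To see this, stop the infinite path at its first vertex $y$ outside $\Bc_{\epsilon_0\rho/4}$. Let $\mathcal S$ consist of the sphere $\partial\Bc_{\epsilon_0\rho/4}$ and the two radial segments joining it to $y$ and to the first vertex of $\pi^\pm$. The $\rho^{2/3}$-neighborhood of $\mathcal S$ lies in $\Bc_{\epsilon_0\rho}$ and misses $F\cup\pi^\mp$. The graph $U$ of Lemma~\ref{lem:tube} avoids $v$ and meets both the stopped path and $\pi^\pm$, which proves $(*)$.

If $u>0$, use $(*)$, with $F=\emptyset$ and any admissible $v$, to join the endpoint of $\gamma^1$ to $\pi^+$ and that of $\gamma^2$ to $\pi^-$. Then follow $\pi^\pm$ to their ends. This is the required extension.

Suppose that $u=0$. By assumption, $\og$ has continuations to every radius that create no new intersection. Erasing their loops preserves this property. By K\"onig's lemma, there are two infinite self-avoiding continuations that create no new intersection. On the $i$-th of them, choose a vertex $x_i$ from which onwards it stays outside $\oB_{\|\og\|}$. Let $F$ be the set of vertices that the two extended paths visit before $x_1$ and $x_2$, respectively. The tails starting at $x_1$ and $x_2$ are disjoint and avoid $F$.

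Let $\mathcal G$ be the graph of open edges on $(\Zb^d\cap\Bc_{\epsilon_0\rho})\setminus F$, with the vertices of $\pi^+$ merged into one vertex $t^+$, and those of $\pi^-$ into one vertex $t^-$. No single vertex of $\mathcal G$ separates $\{x_1,x_2\}$ from $\{t^+,t^-\}$. Indeed, any vertex $v\ne t^\pm$ is avoided by one of the two tails, so $(*)$ gives a connection avoiding $v$. The same statement gives a connection to $t^+$ avoiding $t^-$, and one to $t^-$ avoiding $t^+$.

By Menger's theorem, $\mathcal G$ contains two vertex-disjoint paths from $\{x_1,x_2\}$ to $\{t^+,t^-\}$. Use them in place of the tails, and then follow $\pi^+$ and $\pi^-$ to their ends. The resulting pair is $\rho$-separated and has no new intersection.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:limit} with $\eta=1/10$ and $r_0=(\Rc+\|\og\|+C_\eta)^2$. Since $f(s)\le s^2$, we obtain \eqref{eq:main} for $R\ge R_0$, together with
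\begin{equation}\label{eq:sup}
V(\og)\le\sup_{R>\|\og\|}f(R)\le C(\Rc+\|\og\|)^C.
\end{equation}
For $3<R<R_0$ we have $\psi(R)\ge1/R_0$, so \eqref{eq:main} follows from \eqref{eq:sup} after increasing $C$.

If $Z_R(\og)=0$ for some $R$, then $V(\og)=0$, because $Z_R$ is non-increasing in $R$. Otherwise, let $\og'$ be given by Lemma~\ref{lem:extend}, with $\rho$ large. The walks follow this extension with some probability $P'>0$, and
\[
Z_R(\og)\ge P'\,u^{I(\og')-I(\og)}Z_R(\og'),\qquad R>\rho+1.
\]
By Lemma~\ref{lem:separated}, $V(\og)>0$.

The moment bounds follow from \eqref{eq:sup} and the tail of $\Rc$. The expansion in \eqref{eq:annealed} follows by integrating \eqref{eq:main}. It remains to check that $v>0$ when $u=0$. By $(*)$, the paths $\pi^\pm$ lie in $\Cc$ for large $\rho$. They are disjoint and form a $\rho$-separated pair, so $V(\pi^+,\pi^-)>0$. As in the proof of Lemma~\ref{lem:extend}, it follows that $\Cc$ almost surely contains two disjoint infinite self-avoiding paths.

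Choose a deterministic cube around $0$ that meets two such paths with positive probability, and open all edges inside it. The law of the modified configuration is absolutely continuous with respect to $\Pb$. The cube is $2$-connected, so $0$ can be joined inside it to the last vertices of the two paths in the cube, by routes that meet only at $0$. Hence, with positive probability, there are two infinite self-avoiding open paths from $0$ that meet only at $0$. On this event $V(0,0)>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:measure}]
For $R>\|\og\|+n$, the weighted probability of $\og'$ is
\[
P_\omega(\text{the walks make these steps})\;u^{I(\og')-I(\og)}\,\frac{Z_R(\og')}{Z_R(\og)}.
\]
Let $R\to\infty$. There are finitely many $n$-step extensions, so the limits form a consistent family of probability distributions.
\end{proof}

\section{Walks of fixed length and cut times}
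We finally deduce Theorem~\ref{thm:time} from Theorem~\ref{thm:main} and the exit time estimates of Lemma~\ref{lem:exit}.

\begin{proof}[Proof of Theorem~\ref{thm:time}]
Let $\widetilde w_n$ be the weight after $n$ steps of each walk, so that $\widetilde Z_n(\og)=E_\omega[\widetilde w_n]$. Assume for now that $n^{1/4}\ge\Rc+\|\og\|+C$.

For the lower bound, let $\rho=K\sqrt n$, where $K$ is a large constant. If neither walk has left $\Bc_{2\rho}$ by time $n$, then $\widetilde w_n\ge w_{2\rho}$. Otherwise, one of the walks moves a distance at least $\rho-1$ within $n$ steps after $\tau_\rho$. Using $w_{2\rho}\le w_\rho$, the strong Markov property and \eqref{eq:fast}, we get, for large $n$,
\[
\widetilde Z_n(\og)\ge Z_{2\rho}(\og)-\frac CKZ_\rho(\og).
\]
Thus $\liminf_nn^{\xi/2}\widetilde Z_n(\og)\ge K^{-\xi}(2^{-\xi}-C/K)V(\og)$, and we fix $K$ so that this constant is positive.

For the upper bound, set $\rho_j=2^{-j}\sqrt n$ and $t_j=(1+2^{-j})n/2$. Let $J$ be the largest index with $\rho_J\ge n^{1/4}$. Let $F_j$ be the event that both walks leave $\Bc_{\rho_j}$ by time $t_j$. On $F_j$ we have $\widetilde w_n\le w_{\rho_j}$. On $F_j\setminus F_{j-1}$, one of the walks needs more than $n2^{-j-1}$ steps after $\tau_{\rho_j}$ to leave $\Bc_{2\rho_j}$. By \eqref{eq:slow}, this has probability at most $Ce^{-c2^j}$ given $\og_{\rho_j}$. The same estimate gives $P_\omega(F_J^c)\le Ce^{-c\sqrt n}$. The events $F_0$, $F_j\setminus F_{j-1}$ for $1\le j\le J$, and $F_J^c$ cover the probability space. Hence
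\[
\widetilde Z_n(\og)\le C\sum_{j=0}^Je^{-c2^j}Z_{\rho_j}(\og)+Ce^{-c\sqrt n}
\le Cn^{-\xi/2}\sup_{R\ge n^{1/4}}f(R)+Ce^{-c\sqrt n}.
\]
This completes the proof of \eqref{eq:time}. Together with \eqref{eq:sup} and the bound $\widetilde Z_n\le1$ for smaller $n$, it also gives
\begin{equation}\label{eq:alln}
\widetilde Z_n(\og)\le C(\Rc+\|\og\|)^C(1+n)^{-\xi/2},\qquad n\ge0.
\end{equation}

We turn to cut times, and take $u=0$. Let $\widehat\Pb_0$ be $\Pb_0$ biased by $\deg(0)$. The density between the two measures is bounded above and below, so it suffices to work under $\widehat\Pb_0$. For a path from $0$ to $x$, the product of $\deg(0)$ and its probability equals the product of $\deg(x)$ and the probability of its reversal. Reversing the first $k$ steps and translating by $-X_k$ therefore shows that
\[
h_{k,n}:=\widehat\Eb_0P_\omega\bigl(X[0,k]\cap X[k+1,n]=\emptyset\bigr)
=\widehat\Eb_0P_\omega\bigl(X^1[0,k]\cap X^2[1,n-k]=\emptyset\bigr),
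\]
where $X^1,X^2$ are independent walks from $0$. Conditioning on the first step of $X^2$ and using \eqref{eq:alln}, we obtain
\[
h_{k,n}\le C\bigl(1+\min\{k,n-k-1\}\bigr)^{-\xi/2}.
\]
In the other direction,
\[
h_{k,n}\ge\widehat\Eb_0[\widetilde Z_n(0,0)]\ge cn^{-\xi/2}.
\]
For large $n$, the last inequality follows from Fatou's lemma, \eqref{eq:time} and $v>0$. It extends to all $n\ge1$ because $\widetilde Z_n$ is non-increasing. Since $\xi/2<1$, summing the two bounds over $0\le k<n$ proves the theorem.
\end{proof}

\end{document}
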